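\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Quasi-periodic counterexamples to Mizohata--Takeuchi]{Quasi-periodic counterexamples to the local Mizohata--Takeuchi conjecture and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the local Mizohata--Takeuchi conjecture fails by a power of the radius for every $C^{2,\alpha}$-hypersurface which is not flat. This covers spheres, paraboloids and cones in all dimensions. The counterexamples are quasi-periodic functions with frequencies in number fields of large degree. We first violate an averaged estimate by counting frequencies of bounded height, and then pass to a bounded domain. As an application, we show that Mizohata's condition on the first-order term of a Schr\"odinger equation does not imply well-posedness, even with a loss of derivatives.
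\end{abstract}

\maketitle

\section{Introduction}

Weighted $L^2$-estimates for the Fourier extension operator measure how strongly free waves can concentrate. Let $n\geq 2$ and let $\Sigma\subseteq\R^n$ be a compact hypersurface, possibly with boundary, with surface measure $\sigma$. For $f\in L^2(\sigma)$ and a weight $w:\R^n\to[0,\infty)$ put
\[
Ef(x)=\int_\Sigma e^{2\pi i x\cdot\zeta}f(\zeta)\,d\sigma(\zeta),\qquad \|Xw\|_\infty=\sup_{\ell}\int_\ell w ,
\]
where $\ell$ ranges over all lines in $\R^n$. The \emph{local Mizohata--Takeuchi conjecture} asserts that for every $\varepsilon>0$ and $R\geq1$
\begin{equation}\label{eq:MT}
\int_{B_R}|Ef|^2w\,dx\leq C_{\Sigma,\varepsilon}R^\varepsilon\,\|Xw\|_\infty\|f\|_{L^2(\sigma)}^2 .
\end{equation}
In other words, waves should concentrate no more than the rays along which they travel.

The question goes back to the Cauchy problem
\begin{equation}\label{eq:PDE}
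\left\{\begin{array}{rl}
L_bu:=\partial_tu-i\Delta u-b(x)\cdot\nabla u&=g,\quad (t,x)\in[0,T]\times\R^n,\\
u(0)&=u_0,
\end{array}\right.
\end{equation}
with $b\in C_b^\infty(\R^n;\C^n)$, that is, $b$ and all its derivatives are bounded. Following work of Takeuchi \cite{Takeuchi}, Mizohata \cite{Mizohata} showed that the condition
\begin{equation}\label{eq:Mizohata}
\sup_{x\in\R^n,\ \omega\in S^{n-1},\ s>0}\Big|\int_0^s\operatorname{Im}b(x+r\omega)\cdot\omega\,dr\Big|<\infty
\end{equation}
is necessary for well-posedness in $L^2$. It is sufficient if $n=1$, and also if the derivatives of $b$ are uniformly integrable along lines. Ichinose \cite{Ichinose} showed that well-posedness in $H^\infty=\bigcap_kH^k$ requires the integrals in \eqref{eq:Mizohata} to be $O(\log(2+s))$.

\smallskip

For the sphere and radial weights, \eqref{eq:MT} holds with $\varepsilon=0$ by results of Barcel\'o--Ruiz--Vega \cite{BRV} and Carbery--Soria \cite{CS}. For general weights and strictly convex $\Sigma$ with non-vanishing curvature, Carbery--Iliopoulou--Wang \cite{CIW} proved \eqref{eq:MT} with $R^{\frac{n-1}{n+1}+\varepsilon}$ in place of $R^\varepsilon$.

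On the other hand, Cairo \cite{Cairo} showed that a factor $\log R$ is necessary for every $C^2$-hypersurface which is not contained in a hyperplane. This disproved the original conjecture, which had $\varepsilon=0$, and left \eqref{eq:MT} open. Cairo--Zhang \cite{CZ} then found, for each $k\geq2$, a dense family of convex $C^k$-hypersurfaces with a power loss. Their hypersurfaces are constructed together with the counterexample, so the result does not apply to a prescribed one. To our knowledge, \eqref{eq:MT} has remained undecided for the sphere and the paraboloid. We show the following:

\begin{theorem}[Power loss for every curved hypersurface]\label{thm:Main}
Let $n\geq2$ and $0<\alpha\leq1$. Let $\Sigma\subseteq\R^n$ be a compact $C^{2,\alpha}$-hypersurface whose second fundamental form does not vanish identically. For every sufficiently large $R$ there are a set $S\subseteq\Sigma$ of positive measure and a Schwartz function $w\geq0$, $w\neq0$, such that $f=1_S$ satisfies
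\[
\int_{B_R}|Ef|^2w\,dx\geq R^{\alpha/4000}\,\|Xw\|_\infty\|f\|^2_{L^2(\sigma)}.
\]
\end{theorem}

Hence a connected $C^{2,\alpha}$-hypersurface satisfies \eqref{eq:MT} if and only if it lies in a hyperplane; see Section \ref{sec:Examples}. The theorem also disproves the local form of Stein's conjecture for the extension operator (cf. \cite{Stein,CIW}), which is stronger than \eqref{eq:MT}. We do not determine the sharp exponent.

\medskip

We adopt the quasi-periodic setting of Schippa's work \cite{Schippa} on Strichartz estimates for quasi-periodic functions. There the frequencies lie in a dense module $\omega_1\Z+\ldots+\omega_\nu\Z$ and are measured by their height rather than their size. Lebesgue norms are replaced with mean values, in which only exact resonances contribute. Since frequencies of bounded height are separated, one can pass between mean values and integrals over large domains. In \cite{Schippa} this gives upper bounds for fixed rank $\nu$. Here we prove lower bounds and let $\nu\to\infty$. We write $\MM$ for the mean value.

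\begin{theorem}[Failure of the averaged estimate]\label{thm:Averaged}
Let $\nu\geq2$ be a power of two. There are a non-empty set $\Xi\subseteq\R$ of at most $10^{22\nu}$ frequencies, contained in a module of rank $\nu$, and a trigonometric polynomial $W\geq0$ on $\R^2$, $W\neq 0$, such that $u(x,t)=\sum_{\xi\in\Xi}e^{2\pi i(\xi x+\xi^2t)}$ satisfies
\[
\MM_{x,t}(|u|^2W)\geq\Big(\frac65\Big)^{\nu}\MM_{x,t}(|u|^2)\sup_{x_0,c\in\R}\MM_t\big(W(x_0+ct,t)\big).
\]
\end{theorem}

The proof of Theorem \ref{thm:Main} has two steps:
\begin{itemize}
\item[(i)] We take the frequencies from the ring of integers $\OO$ of a number field of degree $\nu$. Squaring is additive modulo $2$, so the pairs $(\xi,\tau)\in\OO^2$ with $\tau\equiv\xi^2$ modulo $2$ form a lattice. It contains the whole parabola over $\OO$, but only an exponentially small share of every non-vertical line. Counting points of bounded height gives Theorem \ref{thm:Averaged}.
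\item[(ii)] Lattice points of bounded height in a thin strip are collinear. This turns mean values into integrals at a scale which is exponential in $\nu$. A parabolic rescaling then moves the example to a small cap of $\Sigma$.
\end{itemize}

Two further ideas are borrowed. Weights of the form $|h|^2$, where the spectrum of $h$ lies near a progression of high rank, were used by Cairo \cite{Cairo} and Cairo--Zhang \cite{CZ}. Class field towers were used to convert a constant gain per degree into a power gain in the counterexamples to the unit distance conjecture \cite{OpenAI} and to the sum-product conjecture over the reals \cite{BSSZ}.

\medskip

Finally, we return to \eqref{eq:PDE}. Because our loss is much larger than logarithmic, it yields an instability which no finite number of derivatives can absorb.

\begin{theorem}[Ill-posedness under Mizohata's condition]\label{thm:PDE}
Let $n\geq2$. There is $b\in C_b^\infty(\R^n;\C^n)$ with $\int_\ell|b|\leq1$ for every line $\ell$, and there are $u_j\in C^1([0,1];H^\infty)$ and times $t_j\in(0,1/j]$, $j\geq1$, such that
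\[
\|u_j(0)\|_{H^j}+\sup_{0\leq t\leq1}\|L_bu_j(t)\|_{H^j}\leq1,\qquad \|u_j(t_j)\|_{L^2}\geq j .
\]
\end{theorem}

By the closed graph theorem, \eqref{eq:PDE} is then ill-posed in $L^2$ and in $H^\infty$ for every $T>0$. So neither Mizohata's nor Ichinose's necessary condition is sufficient when $n\geq2$.

\medskip

\emph{Outline of the paper.} Section \ref{sec:Prelim} introduces the number fields and a counting lemma which is uniform in the rank. Step (i) is carried out in Section \ref{sec:Averaged} and Step (ii) in Section \ref{sec:Bounded}. In Section \ref{sec:PDE} we prove Theorem \ref{thm:PDE}. Section \ref{sec:Examples} comments on the hypotheses.

\medskip

\textbf{Basic notations:}
\begin{itemize}
\item We let $e(s)=e^{2\pi is}$ and $\hat g(\zeta)=\int g(x)e(-x\cdot\zeta)\,dx$. The \emph{spectrum} of $g$ is the support of $\hat g$.
\item $|A|$ is the cardinality of a finite set $A$, and $\mathcal N_r(A)$ is its open $r$-neighborhood. $B_r$ is the ball of radius $r$ about the origin.
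\item Constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $n$ and $\Sigma$, but never on $\nu$. Further dependence is shown by subscripts.
\end{itemize}

\section{Preliminaries}\label{sec:Prelim}

\subsection{Quasi-periodic functions and heights}

For a trigonometric polynomial $F$ on $\R^k$ let
\[
\MM(F)=\lim_{L\to\infty}(2L)^{-k}\int_{[-L,L]^k}F .
\]
This is the constant coefficient of $F$. In particular, $\MM(|F|^2)$ is the sum of the squared moduli of the coefficients.

Let $K$ be a totally real number field of degree $\nu$, with ring of integers $\OO$, discriminant $d$, and embeddings $\iota_1,\ldots,\iota_\nu:K\to\R$. We identify $K$ with $\iota_1(K)\subseteq\R$. Then $\OO=\omega_1\Z+\ldots+\omega_\nu\Z$ with rationally independent real numbers $\omega_i$. We define the height by
\[
\hgt(\xi)=\max_i|\iota_i(\xi)|.
\]
The norm of a non-zero algebraic integer has modulus at least one. Therefore
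\begin{equation}\label{eq:Separation}
\xi\in\OO\setminus\{0\},\quad\hgt(\xi)\leq L\quad\Longrightarrow\quad|\xi|\geq L^{1-\nu}.
\end{equation}
The map $\iota=(\iota_1,\ldots,\iota_\nu)$ sends $\OO$ onto a lattice of covolume $\sqrt d$ in $\R^\nu$. The dual lattice is the image of the inverse different, whose non-zero elements $\gamma$ satisfy $\prod_i|\iota_i(\gamma)|\geq1/d$.

\subsection{Class field towers}

We need the following consequence of the work of Golod and Shafarevich \cite{GS}; see \cite{Roquette}.

\begin{theorem}[Golod--Shafarevich]\label{thm:GS}
Let $F$ be a real quadratic field in which at least eight primes ramify. Then the maximal pro-$2$ extension of $F$ which is unramified at all finite and infinite places has infinite degree.
\end{theorem}

Throughout we let $\varrho=15000$.

\begin{lemma}\label{lem:Fields}
For every power of two $\nu\geq2$ there is a totally real field $K$ of degree $\nu$ such that $d\leq\varrho^\nu$ and $2\OO$ is a product of at most $\nu/2$ distinct prime ideals.
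\end{lemma}

\begin{proof}
Let $d_0=3\cdot5\cdot7\cdot11\cdot13\cdot17\cdot19\cdot41=198843645$ and $F=\Q(\sqrt{d_0})$. Since $d_0\equiv5$ modulo $8$, the discriminant of $F$ is $d_0$ and the prime $2$ is inert. Eight primes ramify, so Theorem \ref{thm:GS} applies. An infinite pro-$2$ group has open subgroups of every index $2^k$. Hence there is an extension $K/F$ of degree $\nu/2$ which is unramified at all places. It is totally real, and $d=d_0^{\nu/2}\leq\varrho^\nu$. The prime $2$ is unramified in $K$, and every prime above it has residue degree at least two.
\end{proof}

From now on $K$ is the field given by Lemma \ref{lem:Fields}.

\subsection{Counting frequencies}

We can only afford to lose a factor $(1+\varepsilon)^\nu$ when counting. Cubes are understood to be closed and parallel to the axes.

\begin{lemma}\label{lem:Counting}
Let $Q\subseteq\R^\nu$ be a cube of side $L$, and let $k\in\{1,2\}$. Every coset of $k\OO$ in $\OO$ has at most $(L/k+\varrho)^\nu d^{-1/2}$ elements $\xi$ with $\iota(\xi)\in Q$.
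\end{lemma}

\begin{proof}
After a translation and a dilation it suffices to treat $k=1$. Write $Q=I_1\times\ldots\times I_\nu$. Selberg's majorant (see \cite{Vaaler}) is a continuous integrable function $S_i\geq1_{I_i}$ with $\int S_i=L+\varrho$ and $\hat S_i(s)=0$ for $|s|\geq1/\varrho$. Let $S(y)=\prod_iS_i(y_i)$.

Since $d\leq\varrho^\nu$, every non-zero vector of the dual lattice has a coordinate of modulus at least $1/\varrho$. So $\hat S$ vanishes at these vectors, and
\[
\sum_{\xi\in\OO}S(y+\iota(\xi))=(L+\varrho)^\nu d^{-1/2}
\]
for almost every $y$. The left-hand side is lower semicontinuous, so it is bounded by the right-hand side for every $y$. Take $y=0$.
\end{proof}

For lower bounds we are free to move the box. Given a lattice and a box, the mean number of lattice points in a translate of the box is the volume divided by the covolume. Some translate contains at least this many points. After a further translation by a lattice vector, it also contains the origin.

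\section{Weighted estimates upon averaging}\label{sec:Averaged}

In this section we construct the frequency sets and prove Theorem \ref{thm:Averaged}.

\subsection{A lattice containing the parabola}

Define
\[
\Gamma=\{(\xi,\tau)\in\OO^2:\ \tau-\xi^2\in2\OO\}.
\]
Since $(\xi+\xi')^2-\xi^2-\xi'^2\in2\OO$, this is a subgroup of $\OO^2$. Its index is $2^\nu$, so its image under $\iota\times\iota$ is a lattice of covolume $2^\nu d$ in $\R^{2\nu}$. It contains $(\xi,\xi^2)$ for every $\xi\in\OO$. Lines behave differently:

\begin{lemma}\label{lem:Lines}
Let $c\in K$. The elements $\xi\in\OO$ with $(\xi,c\xi)\in\Gamma$ lie in at most $2^{\nu/2}$ cosets of $2\OO$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a prime above $2$, and let $(\xi,c\xi)\in\Gamma$. If $c$ is $\mathfrak p$-integral, then $\xi(\xi-c)=0$ in the field $\OO/\mathfrak p$, so $\xi\equiv0$ or $\xi\equiv c$ modulo $\mathfrak p$. Otherwise $c\xi\in\OO$ forces $\xi\equiv0$ modulo $\mathfrak p$. In both cases there are at most two possible residues. The claim follows from Lemma \ref{lem:Fields} and the Chinese remainder theorem.
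\end{proof}

\subsection{The frequency sets}

We fix the absolute constants
\[
L_0=1000\varrho,\qquad L_1=40\varrho,\qquad L_2=25L_0^2 .
\]
They satisfy $2L_1L_2<10^{22}$ and
\begin{equation}\label{eq:Constants}
L_0+L_1+\varrho\leq1.05L_0,\qquad L_1+2\varrho\leq1.05L_1,\qquad L_2+L_0^2+2\varrho\leq1.05L_2 .
\end{equation}
The following parameters depend on $\nu$:
\[
M=10^{22\nu},\qquad N=M^2,\qquad G=(6/5)^\nu .
\]

By the last paragraph of Section \ref{sec:Prelim}, there are cubes $Q_0,Q_1,Q_2\subseteq\R^\nu$ of sides $L_0,L_1,L_2$, each containing the origin, such that the sets
\[
\Xi=\{\xi\in\OO:\iota(\xi)\in Q_0\},\qquad P=\{(\xi,\tau)\in\Gamma:\iota(\xi)\in Q_1,\ \iota(\tau)\in Q_2\}
\]
satisfy
\begin{equation}\label{eq:Lower}
|\Xi|\geq L_0^\nu d^{-1/2},\qquad|P|\geq(L_1L_2/2)^\nu d^{-1}.
\end{equation}
Let $A=\{(\xi,\xi^2):\xi\in\Xi\}\subseteq\Gamma$. We regard $A$ and $P$ as subsets of $\R^2$. They lie in a ball whose radius does not depend on $\nu$. Lemma \ref{lem:Counting} gives $|A|,|P|\leq M$. By \eqref{eq:Separation}, distinct elements of $\Xi$ are at distance at least $1/M$.

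\begin{proposition}\label{prop:Sets}
There is $m\geq1$ such that every non-vertical line in $\R^2$ contains at most $m$ points of $P$, and
\begin{equation}\label{eq:Gain}
\frac{|A|\,|P|}{|A+P|}\geq G\,m .
\end{equation}
\end{proposition}

\begin{proof}
Let $m=2^{\nu/2}(1.05L_1/2)^\nu d^{-1/2}$. Fix $p\in P$ and $c\in K$, and consider the points $(\xi,\tau)\in P$ on the line through $p$ with slope $c$. Such a point is determined by $\xi$, and its difference with $p$ lies in $\Gamma$. By Lemma \ref{lem:Lines}, $\xi$ belongs to one of at most $2^{\nu/2}$ cosets of $2\OO$. Lemma \ref{lem:Counting} and \eqref{eq:Constants} show that there are at most $m$ such points. As $p$ is one of them, $m\geq1$. A non-vertical line through two points of $P$ has its slope in $K$, so the first claim follows.

Next, let $(\xi,\tau)\in A+P\subseteq\Gamma$. Then $\iota(\xi)$ lies in the cube $Q_0+Q_1$ of side $L_0+L_1$, and $\iota(\tau)$ lies in the cube $[0,L_0^2]^\nu+Q_2$ of side $L_0^2+L_2$. Moreover, $\xi$ determines $\tau$ modulo $2\OO$. Applying Lemma \ref{lem:Counting} twice, we find
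\[
|A+P|\leq(1.05L_0)^\nu(1.05L_2/2)^\nu d^{-1}.
\]
When this is combined with \eqref{eq:Lower}, the discriminant and the side lengths cancel:
\[
\frac{|A|\,|P|}{m\,|A+P|}\geq\Big(\frac{\sqrt2}{1.05^3}\Big)^\nu\geq\Big(\frac65\Big)^\nu .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Averaged}]
Let $h(x,t)=\sum_{(\xi,\tau)\in P}e(\xi x+\tau t)$ and $W=|h|^2$. The coefficients of $uh$ are supported in $A+P$ and sum to $|A||P|$. By the Cauchy--Schwarz inequality and \eqref{eq:Gain},
\[
\MM(|u|^2W)\geq\frac{|A|^2|P|^2}{|A+P|}\geq G\,|A|\cdot m|P|.
\]
We have $\MM(|u|^2)=|A|$. The mean of $t\mapsto W(x_0+ct,t)$ is at most the number of pairs $p,p'\in P$ with $(p-p')\cdot(c,1)=0$. For fixed $p$, the points $p'$ lie on a non-vertical line. So there are at most $m|P|$ pairs.
\end{proof}

\section{Weighted estimates on bounded domains}\label{sec:Bounded}

We now replace mean values with integrals. We embed $\R^2$ into $\R^n$ by $(\xi,\tau)\mapsto(\xi,0,\ldots,0,\tau)$ and regard $A$ and $P$ as subsets of $\R^n$.

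\subsection{Frequencies in thin strips}

At resolution $1/N$ all near-resonances are exact, except in directions which are almost horizontal.

\begin{lemma}\label{lem:Strips}
Let $\omega\in S^{n-1}$ with $|\omega_n|\geq1/M$. Then
\[
\#\{(p,p')\in P^2:|(p-p')\cdot\omega|\leq1/N\}\leq m|P|.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of $(\xi,\tau)\in P-P$ with $|\xi\omega_1+\tau\omega_n|\leq1/N$. Its elements satisfy $\hgt(\xi)\leq L_1$ and $\hgt(\tau)\leq L_2$. For $(\xi,\tau),(\xi',\tau')\in Z$ we have
\[
\omega_n(\xi\tau'-\xi'\tau)=\xi(\xi'\omega_1+\tau'\omega_n)-\xi'(\xi\omega_1+\tau\omega_n).
\]
Hence $|\xi\tau'-\xi'\tau|\leq2L_1/M<(2L_1L_2)^{1-\nu}$. This determinant belongs to $\OO$ and has height at most $2L_1L_2$, so it vanishes by \eqref{eq:Separation}. Thus $Z$ lies on a line through the origin.

If $(0,\tau)\in Z$, then $|\tau|\leq1/M<L_2^{1-\nu}$, and $\tau=0$ by \eqref{eq:Separation}. So the line can be taken non-vertical. By Proposition \ref{prop:Sets}, each $p$ has at most $m$ partners $p'$.
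\end{proof}

\subsection{Localized weights}

Fix a Schwartz function $\psi$ on $\R^n$ with $\psi(0)=1$ and spectrum in $B_{1/2}$. Consider a diagonal matrix
\begin{equation}\label{eq:Matrix}
D=\operatorname{diag}(\mu,\ldots,\mu,\beta),\qquad0<|\beta|\leq\mu/M .
\end{equation}
We define
\[
h_D(x)=\psi(Dx/N)\sum_{p\in P}e(p\cdot Dx),\qquad w_D=|h_D|^2,\qquad V=|\det D|\,N^{-n}.
\]
The weight $w_D$ is adapted to a tube of length $N/|\beta|$ and width $N/\mu$. The condition in \eqref{eq:Matrix} makes this tube so thin that the directions excluded in Lemma \ref{lem:Strips} are harmless.

\begin{proposition}\label{prop:Weights}
The following estimates hold uniformly in $D$.
\begin{itemize}
\item[(a)] $\|Xw_D\|_\infty\lesssim N|\beta|^{-1}\,m|P|$.
\item[(b)] Let $C\geq1$ and $\zeta_0\in\R^n$. If $g$ is bounded and continuous, with spectrum in $\zeta_0+D\mathcal N_{C/N}(A)$, then
\[
\int_{\R^n}|g|^2w_D\,dx\gtrsim_C\frac{|g(0)|^2|P|^2}{|A+P|\,V}\geq G\,m|P|\,\frac{|g(0)|^2}{|A|\,V}.
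\]
\end{itemize}
\end{proposition}

\begin{proof}
(a) Consider a line $x_0+sv$ with $|v|=1$. Write $Dv=r\omega$ with $r>0$ and $|\omega|=1$. Then
\[
r^{-1}=|D^{-1}\omega|\leq\mu^{-1}+|\omega_n||\beta|^{-1}\leq|\beta|^{-1}(M^{-1}+|\omega_n|).
\]
Let $y_0=Dx_0$ and $\chi(s)=|\psi((y_0+s\omega)/N)|^2$. The function $\chi$ has spectrum in $[-1/N,1/N]$, and $\|\chi\|_{L^1}\lesssim N$. Changing variables and expanding the square, we obtain
\[
\int_\R w_D(x_0+sv)\,ds\leq r^{-1}\sum_{p,p'\in P}\Big|\int_\R\chi(s)\,e\big(s(p-p')\cdot\omega\big)\,ds\Big|\lesssim r^{-1}N\,J,
\]
where $J$ is the number of pairs with $|(p-p')\cdot\omega|\leq1/N$. If $|\omega_n|\geq1/M$, then $r^{-1}\leq2|\beta|^{-1}$, and $J\leq m|P|$ by Lemma \ref{lem:Strips}. Otherwise $r^{-1}\leq2(M|\beta|)^{-1}$ and $J\leq|P|^2\leq M|P|$. In both cases (a) follows.

(b) The function $gh_D$ is in $L^2$. Its spectrum lies in $\zeta_0+D\mathcal N_{(C+1)/N}(A+P)$, a set of measure $O_C(|A+P|V)$. By Fourier inversion, the Cauchy--Schwarz inequality and Plancherel's theorem,
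\[
|g(0)|^2|P|^2=|g(0)h_D(0)|^2\lesssim_C|A+P|\,V\,\|gh_D\|_{L^2}^2 .
\]
This is the first inequality. The second one is \eqref{eq:Gain}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Main}}

Choose an interior point of $\Sigma$ at which the second fundamental form is non-zero. Rigid motions of $\Sigma$ do not affect the claim. So we may suppose that this point is the origin and that, near it, $\Sigma$ is the graph $\zeta_n=\phi(\zeta')$ of a function with
\[
\phi(\zeta')=q(\zeta')+O(|\zeta'|^{2+\alpha}),\qquad\kappa:=q(e_1)>0 .
\]
Here $q$ is a quadratic form on $\R^{n-1}$. Let $\nu$ be large, and put
\[
\delta=N^{-1/\alpha},\qquad D=\operatorname{diag}(\delta,\ldots,\delta,\kappa\delta^2),\qquad w=w_D .
\]
Since $\delta\leq M^{-2}$, condition \eqref{eq:Matrix} holds, and $V\sim\delta^{n+1}N^{-n}$. Define
\[
S=\bigcup_{\xi\in\Xi}\Big\{(\delta\eta',\phi(\delta\eta')):|\eta'-\xi e_1|\leq\frac1{2N}\Big\},\qquad f=1_S .
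\]
The caps are disjoint because $\Xi$ is $1/M$-separated. Therefore
\begin{equation}\label{eq:Caps}
Ef(0)=\|f\|_{L^2(\sigma)}^2=\sigma(S)\sim|A|(\delta/N)^{n-1}\sim|A|\,V\,N\delta^{-2}.
\end{equation}
On the cap belonging to $\xi$ we have
\[
\frac{\phi(\delta\eta')}{\kappa\delta^2}=\frac{q(\eta')}{\kappa}+O(\delta^\alpha)=\xi^2+O(1/N).
\]
Thus $S\subseteq D\mathcal N_{C/N}(A)$ with $C=C(\Sigma)$, and Proposition \ref{prop:Weights}(b) applies to $g=Ef$. Using \eqref{eq:Caps} and then Proposition \ref{prop:Weights}(a), we find
\begin{equation}\label{eq:Global}
\int_{\R^n}|Ef|^2w\,dx\gtrsim G\,m|P|\,N\delta^{-2}\|f\|^2_{L^2(\sigma)}\gtrsim G\,\|Xw\|_\infty\|f\|^2_{L^2(\sigma)}.
\end{equation}

It remains to restrict to a ball. Let $R_\nu=MN\delta^{-2}$. For $|x|\geq R_\nu$ we have $|Dx|/N\geq\kappa M$. Since $|Ef|\leq\sigma(S)$ and $\psi$ decays rapidly,
\[
\int_{|x|\geq R_\nu}|Ef|^2w\,dx\leq\frac{\sigma(S)^2|P|^2}{V}\int_{|y|\geq\kappa M}|\psi(y)|^2dy\lesssim\frac{\sigma(S)^2|P|^2}{VM^{3}}.
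\]
On the other hand, $|A+P|\leq M^2$. So the first inequality in Proposition \ref{prop:Weights}(b) shows that the integral over $\R^n$ is $\gtrsim\sigma(S)^2|P|^2/(VM^2)$. For large $\nu$, at least half of the integral in \eqref{eq:Global} therefore comes from $B_{R_\nu}$.

Finally, $R_\nu=M^{3+4/\alpha}\leq10^{154\nu/\alpha}$. Given a large $R$, let $\nu$ be the largest power of two with $10^{154\nu/\alpha}\leq R$. Then $R_\nu\leq R<10^{308\nu/\alpha}$. As $\log_{10}(6/5)>0.079$,
\[
G\geq R^{0.079\alpha/308}\geq R^{\alpha/3900}.
\]
For large $R$ the difference between $\alpha/3900$ and $\alpha/4000$ absorbs the implicit constants. \qed

\section{Ill-posedness for Schr\"odinger equations with first-order terms}\label{sec:PDE}

This section contains the proof of Theorem \ref{thm:PDE}. We take $b=z\gamma w_De_n$, where $\gamma>0$ is a normalization and $z$ is a complex parameter. Proposition \ref{prop:Weights} shows that the derivative of the solution at $z=0$ is large. For real $z$ the $L^2$-norm is almost conserved. Together these facts force exponential growth for some complex $z$.

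\subsection{Growth from a large derivative}

We use the following form of the two-constants theorem.

\begin{lemma}\label{lem:TwoConstants}
Let $F$ be holomorphic near the closed unit disc, and let $B\geq2$. Suppose that $|F|\leq2$ on $[-1,1]$ and $|F|\leq e^B$ on the disc. Then $|F'(0)|\leq2e^2B$.
\end{lemma}

\begin{proof}
The function $\theta(z)=\frac2\pi\big|\arg\frac{1+z}{1-z}\big|$ is bounded and harmonic in the upper and in the lower half-disc. It equals $0$ on $(-1,1)$ and $1$ on the two open arcs. The maximum principle gives $\log|F|\leq\log2+B\theta$. For $|z|\leq1/2$ we have $\theta(z)\leq2|z|$. Hence $|F|\leq2e^2$ on the circle $|z|=1/B$, and Cauchy's estimate concludes the proof.
\end{proof}

\subsection{A single frequency scale}

\begin{proposition}\label{prop:Block}
For every $j\geq1$ there are a Schwartz function $b_j:\R^n\to\C^n$, a solution $U_j\in C^1([0,1];H^\infty)$ of $L_{b_j}U_j=0$, and $t_j\in(0,1/j]$ such that
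\[
\|X|b_j|\|_\infty\leq2^{-j},\quad\|b_j\|_{C^j}\leq2^{-j},\quad\|U_j(0)\|_{H^j}\leq\tfrac12,\quad\|U_j(t_j)\|_{L^2}\geq j .
\]
\end{proposition}

\begin{proof}
We take $\nu$ large depending on $j$.

\smallskip

\emph{The coefficient.} Let
\[
\lambda=N^{j+3},\qquad\beta=-\frac{N^2}{2\lambda},\qquad D=\operatorname{diag}(N,\ldots,N,\beta).
\]
Then \eqref{eq:Matrix} holds. By Proposition \ref{prop:Weights}(a), $\|Xw_D\|_\infty\lesssim\lambda N^{-1}m|P|$. So we can choose
\[
\gamma\sim\frac{2^{-j}N}{\lambda\,m|P|}
\]
such that $a=\gamma w_D\geq0$ satisfies $\|Xa\|_\infty\leq2^{-j}$. We have $\|w_D\|_{L^\infty}\lesssim|P|^2$, and hence $\|a\|_{L^\infty}\lesssim N^2/\lambda=N^{-j-1}$. The spectrum of $a$ lies in a ball $B_\Omega$ with $\Omega\sim N$. By Bernstein's inequality, for large $\nu$,
\begin{equation}\label{eq:Small}
\|a\|_{C^j}\leq2^{-j},\qquad\|\partial_na\|_{L^\infty}\leq1,\qquad2\pi\Omega\|a\|_{L^\infty}\leq\tfrac14 .
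\end{equation}

\smallskip

\emph{The free solution.} Let $\hat\varphi$ be the $L^2$-normalized indicator function of the set $\lambda e_n+D\mathcal N_{1/(2N)}(A)$, which has measure $\sim|A|V$. Let $v(t)=e^{it\Delta}\varphi$. For $\zeta=\lambda e_n+D\eta$ in this set,
\[
|\zeta|^2-\lambda^2=N^2(|\eta'|^2-\eta_n)+\beta^2\eta_n^2=O(N),\qquad\zeta_n-\lambda=O(1).
\]
Put $t_j=c/N$, with $c>0$ small and independent of $\nu$ and $j$. For $0\leq t\leq t_j$ the factor $\exp(-4\pi^2it(|\zeta|^2-\lambda^2))$ has real part at least $1/2$ on the support of $\hat\varphi$. Therefore $|v(t,0)|^2\gtrsim|A|V$, and Proposition \ref{prop:Weights}(b) yields
\[
\int|v(t)|^2w_D\,dx\gtrsim G\,m|P|,\qquad0\leq t\leq t_j .
\]
Moreover, $\|\partial_nv(t)-2\pi i\lambda v(t)\|_{L^2}\lesssim1$. Consequently,
\[
\operatorname{Im}\int w_D\,\partial_nv\,\bar v\,dx=2\pi\lambda\int|v|^2w_D\,dx+O(|P|^2)\gtrsim\lambda\,G\,m|P|,
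\]
where the error is absorbed because $|P|\leq M\leq\lambda/M$. Integrating in time, we get
\begin{equation}\label{eq:FirstIterate}
\Big|\int_0^{t_j}\!\!\int a\,\partial_nv\,\bar v\,dx\,dt\Big|\gtrsim\gamma\,t_j\,\lambda\,G\,m|P|\sim2^{-j}G .
\end{equation}

\smallskip

\emph{The perturbed solution.} Define $v_0=v$ and
\[
v_k(t)=\int_0^te^{i(t-s)\Delta}\big(a\,\partial_nv_{k-1}(s)\big)\,ds,\qquad k\geq1 .
\]
By induction, $v_k(t)$ has spectrum in $B_{2\lambda+k\Omega}$, and
\[
\|v_k(t)\|_{L^2}\leq\frac{(2\pi t\|a\|_{L^\infty})^k}{k!}\prod_{l=0}^{k-1}(2\lambda+l\Omega).
\]
By \eqref{eq:Small} and the ratio test, $u^z=\sum_kz^kv_k$ converges in $C([0,1];H^s)$ for every $s$, uniformly in $|z|\leq2$. It solves
\[
\partial_tu^z-i\Delta u^z=za\,\partial_nu^z,\qquad u^z(0)=\varphi,
\]
so $u^z\in C^1([0,1];H^\infty)$. For real $z\in[-1,1]$, integration by parts gives
\[
\frac d{dt}\|u^z\|_{L^2}^2=-z\int(\partial_na)|u^z|^2dx .
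\]
By \eqref{eq:Small} it follows that $\|u^z(t)\|_{L^2}\leq2$ on $[0,1]$ for such $z$.

\smallskip

\emph{Choice of $z$.} The function $F(z)=\int u^z(t_j)\overline{v(t_j)}\,dx$ is holomorphic for $|z|<2$ and bounded by $2$ on $[-1,1]$. Since $e^{it\Delta}$ is unitary, $F'(0)$ is the double integral in \eqref{eq:FirstIterate}. For large $\nu$, Lemma \ref{lem:TwoConstants} therefore provides $z$ with $|z|\leq1$ and
\[
\|u^z(t_j)\|_{L^2}\geq|F(z)|\geq\exp\big(c'2^{-j}(6/5)^\nu\big),
\]
where $c'=c'(n)>0$. In contrast, $\|\varphi\|_{H^j}\lesssim_j\lambda^j=10^{44j(j+3)\nu}$. So for large $\nu$ the claim holds with $b_j=zae_n$ and $U_j=u^z/(2\|\varphi\|_{H^j})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:PDE}}

The set $\{\nabla U_j(t):0\leq t\leq1\}$ is compact in $H^j$, and $b_k$ is a Schwartz function. Hence, for all $j$ and $k$,
\[
\sup_{0\leq t\leq1}\|b_k(\cdot-y)\cdot\nabla U_j(t)\|_{H^j}\to0\quad\text{as }|y|\to\infty .
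\]
We can therefore choose $x_1,x_2,\ldots\in\R^n$ recursively, with finitely many conditions at each step, such that
\[
\sup_{0\leq t\leq1}\|b_k(\cdot-x_k)\cdot\nabla U_j(t,\cdot-x_j)\|_{H^j}\leq2^{-k-1}\quad\text{whenever }k\neq j .
\]
Let $b=\sum_kb_k(\cdot-x_k)$ and $u_j(t,x)=U_j(t,x-x_j)$. By Proposition \ref{prop:Block}, the series for $b$ converges uniformly with all derivatives, and $\int_\ell|b|\leq1$ for every line $\ell$. Furthermore,
\[
L_bu_j=-\sum_{k\neq j}b_k(\cdot-x_k)\cdot\nabla u_j ,
\]
so $\|L_bu_j(t)\|_{H^j}\leq1/2$ on $[0,1]$. The remaining assertions are contained in Proposition \ref{prop:Block}. \qed

\section{Examples}\label{sec:Examples}

We close with examples which explain the hypotheses.

\subsection{Flat hypersurfaces}

Let $\Sigma\subseteq\{\zeta_n=0\}$. Then $Ef$ does not depend on $x_n$. Integrating first in $x_n$ and then applying Plancherel's theorem gives
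\[
\int_{\R^n}|Ef|^2w\,dx\leq\|Xw\|_\infty\|f\|^2_{L^2(\sigma)}.
\]
A connected hypersurface with vanishing second fundamental form lies in a hyperplane. So the curvature hypothesis in Theorem \ref{thm:Main} is necessary.

\subsection{Periodic functions}

For $K=\Q$ we have $\xi^2\equiv\xi$ modulo $2$. The lattice $\Gamma$ then contains all integer points of the line $\tau=\xi$, and nothing is gained. More generally, a prime above $2$ with residue field $\mathbb F_{2^k}$ contributes the factor $2^{k-1}$: over this field the parabola has $2^k$ points and meets a line in at most two. This is why Lemma \ref{lem:Fields} excludes primes of residue degree one. For a fixed field the total gain is bounded, so the construction needs quasi-periodic functions of unbounded rank.

\begin{remark}
The exponent $\alpha/4000$ has not been optimized, and it is far from the upper bound $\frac{n-1}{n+1}$ of \cite{CIW}. The best exponent for the sphere and the paraboloid remains open. The H\"older continuity of the second derivatives is used only to approximate $\Sigma$ by a quadric on a cap of size $N^{-1/\alpha}$. We do not know whether every curved hypersurface of class $C^2$ has a power loss.
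\end{remark}

\end{document}
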